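\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sp}{\operatorname{Sp}}

\title{Zariski Multiplets of Optimal Growth from Nodal Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of growth of Zariski multiplets of irreducible plane curves with only nodes and cusps. In every sufficiently large degree $d$ we construct $2^{cd^2}$ such curves with the same singularities and pairwise non-homeomorphic complements, where $c>0$ is an absolute constant. We also show that there are at most $2^{12d^2}$ topological types. The curves are discriminants of nodal threefolds fibred in curves over the plane.
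\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Zariski's sextics with six cusps \cite{Z29} show that two irreducible complex plane curves can have the same degree and singularities and yet be embedded differently in $\PP^2$. Since the work of Artal \cite{A94} two such curves are called a \emph{Zariski pair}, and a larger collection a \emph{Zariski multiplet}. We study the quantitative side of this phenomenon in its classical setting:
\begin{quote}
How many topological types of pairs $(\PP^2,B)$ can occur, if $B$ is irreducible of degree $d$ with given numbers of nodes and cusps and no other singularities?
\end{quote}

L\"onne and Penegini \cite{LP18} used branch curves of generic projections of surfaces isogenous to a product. For each $\varepsilon>0$ and infinitely many $d$ they obtained multiplets of cardinality $N_d$ with $\log_2N_d\geq(\frac{8}{14}d)^{1/(2+\varepsilon)}$. We raise the exponent of $d$ from just below $\frac12$ to $2$, we do so in all large degrees, and we show that $2$ is optimal.

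\begin{theo}\label{main}
There is a constant $c>0$ such that for every sufficiently large $d$ there is a Zariski $N_d$-plet of irreducible plane curves of degree $d$, whose only singularities are nodes and ordinary cusps, with
\[
\log_2N_d\ \geq\ c\,d^2 .
\]
Even the complements of these curves are pairwise non-homeomorphic.

Conversely, for every $d$ the reduced plane curves of degree $d$ with only nodes and ordinary cusps have at most $2^{12d^2}$ embedded topological types.
\end{theo}

Let us compare this with other earlier results. The multiplets of Artal and Tokunaga \cite{AT04} grow linearly with the degree, and those of Shimada \cite{S22} grow like $d^{62}$. Both consist of reducible curves. Degtyarev \cite{D09} found a number of equisingular families of irreducible curves which is exponential in $d$. His curves have a point of multiplicity $d-3$, and he left open whether their topological types differ. For smooth \emph{real} plane curves, Orevkov and Kharlamov \cite{OK00} proved that the logarithm of the number of isotopy types has order $d^2$. Theorem \ref{main} is a complex counterpart of their result.

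As in \cite{K99,LP18}, our curves are discriminants of maps to $\PP^2$, but the source is a threefold and the fibres are curves. We start from a grid of $n^2$ points in the plane, where $n+1=q$ is a power of $2$. For an arbitrary subset $J$ of the grid we place three surfaces in a fivefold so that they meet exactly over $J$. A general complete intersection threefold containing them has a node at each meeting point, and its discriminant is an irreducible curve with nodes and cusps of degree only $O(n)$. An isogeny of elliptic curves of degree $n$ attaches to each grid point its own plane in $\FF_q^3$. The twisted cohomology classes of the three surfaces record which of these planes occur at nodes, and so they determine $J$. The complement of one curve carries only $2^{O(n\log n)}$ triples of such classes, while there are $2^{n^2}$ subsets $J$.

Several ingredients come from elsewhere. For the nodes forced on a hypersurface by a subvariety of middle dimension, see Thomas \cite{T05}. The local classes which we use are a version, with finite twisted coefficients, of the singularities of normal functions of Green and Griffiths \cite{GG07,BFNP09}. Characters and coverings are used to label intersection data of plane curves in the linking and splitting invariants of \cite{GM16,Sh18}. The passage from equations to vanishing in Proposition \ref{regular} follows the method of Bertram, Ein and Lazarsfeld \cite{BEL91}.
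\medskip

The paper is arranged as follows. In Section \ref{prelim} we construct the three surfaces and bound the degrees of their equations. In Section \ref{threefolds} we study the threefolds and their discriminants, and we define and compute the topological invariant. In Section \ref{multiplets} we prove the upper bound and conclude the proof of Theorem \ref{main}.

We work over $\CC$, and cusps are always ordinary.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on three surfaces meeting over a grid}\label{prelim}

Fix once and for all an elliptic curve $\tilde E$ with origin $0$, and an embedding $z\mapsto\ell_1(z)$ of $\tilde E$ as a cubic in the dual plane. Thus $\ell_1(z)$ is a line in $\PP^2$. A \emph{constant} is a number that depends on these choices only.

Let $q\geq4$ be a power of $2$, let $n=q-1$, and let $K\subset\tilde E$ be a cyclic subgroup of order $n$. Put $E=\tilde E/K$, with origin $o$, and
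\[
Y=E\times\PP^2,\qquad M=\PP^2\times Y,\qquad
\OO(i,j,k)=\OO_{\PP^2}(i)\boxtimes\OO_E(j\,o)\boxtimes\OO_{\PP^2}(k).
\]
The line bundle $P=\OO(1,3,1)$ is very ample on $M$. We denote by $\pi\colon M\to\PP^2$ the first projection, and call \emph{vertical} the directions along its fibres.

Let $\ell_2(z)$ be the image of $\ell_1(z)$ under one general projectivity. Then the $2n$ lines $\ell_1(\lambda),\ell_2(\mu)$ with $\lambda,\mu\in K$ are distinct, and so are the $n^2$ \emph{grid points}
\[
x_{\lambda\mu}=\ell_1(\lambda)\cap\ell_2(\mu).
\]
Each grid point lies on exactly two of the lines. Consider the smooth surfaces
\[
\Sigma_i=\{(x,z): x\in\ell_i(z)\}\quad(i=1,2),\qquad \Sigma_3=\PP^2\times\{0\}
\]
in $\PP^2\times\tilde E$, and their disjoint union $\Sigma$. The projection $\sigma\colon\Sigma\to\PP^2$ is finite and flat of degree $3+3+1=7$, and its differential has rank at least $1$ everywhere.

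The natural map $\nu\colon\Sigma\to\PP^2\times E$ is an immersion. The $3n$ translates of the $\Sigma_i$ under $K$ are distinct, so the pairs of distinct points of $\Sigma$ with the same image under $\nu$ form a set of dimension at most $1$. The preimage of $(x_{\lambda\mu},o)$ consists of three \emph{marked points}
\begin{equation}\label{marked}
(x_{\lambda\mu},\lambda)\in\Sigma_1,\qquad (x_{\lambda\mu},\mu)\in\Sigma_2,\qquad (x_{\lambda\mu},0)\in\Sigma_3 .
\end{equation}
The three corresponding branches of $\nu(\Sigma)$ cross normally, because the first two meet the third transversally along the distinct lines $\ell_1(\lambda)$ and $\ell_2(\mu)$.

The pull-back of $\OO_{\PP^2}(1)\boxtimes\OO_{\tilde E}(3\cdot0)$ to $\Sigma$ is very ample. Let $\mathcal A$ be its ninth power, and put $\mathcal N=\mathcal A\otimes\sigma^*\OO(4n)$. Recall that sections of the $k$-th power of a very ample bundle can be prescribed modulo $\mm_{y_i}^{k_i}$ at distinct points $y_i$ whenever $\sum k_i\leq k+1$.

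\begin{lem}\label{interp}
Let $T\subset\Sigma$ consist of the $3n^2$ marked points and at most two further points. Then the $1$-jets of a section of $\mathcal N$ at the points of $T$ can be prescribed arbitrarily.
\end{lem}

\begin{proof}
Let $x\in\sigma(T)$. If $x$ is a grid point, the $2n-2$ lines which miss it cover all other grid points. If it is not, one of the two families of $n$ lines misses $x$ and covers the grid. Adding suitable lines, we get a form $u_x$ of degree $2n$ which vanishes on $\sigma(T)\setminus\{x\}$ but not at $x$. At most five points of $T$ lie over $x$, and a section $s_x$ of $\mathcal A$ can have arbitrary $1$-jets at them. Hence the sections $\sum_xu_x^2s_x$ suffice.
\end{proof}

We now lift $\nu$ to $M$, keeping a chosen set of triple points and separating the branches everywhere else. Let $Q$ be the nondegenerate quadratic form
\[
Q=x_1^2+x_2^2+x_3^2-2x_1x_2-2x_2x_3-2x_3x_1 .
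\]

\begin{prop}\label{config}
For every subset $J\subset K\times K$ there is a morphism $\phi\colon\Sigma\to\PP^2$ with $\phi^*\OO(1)=\mathcal N$ such that $\iota=(\nu,\phi)\colon\Sigma\to M$ has the following properties.
\begin{enumerate}
\item It embeds each $\Sigma_i$ as a smooth surface $D_i$. For $i\neq j$ the set $D_i\cap D_j$ equals
\[
\Theta=\{y_{\lambda\mu}:(\lambda,\mu)\in J\},
\]
where $y_{\lambda\mu}$ is the common image of the three points \eqref{marked}.
\item At each point of $\Theta$ there are local coordinates $x_1,x_2,x_3$ on $\PP^2\times E$ and $w_1,w_2$ on the last factor of $M$, such that $Q$ does not vanish on the tangent line of $E$, the tangent planes of the $D_i$ span the hyperplane $w_2=0$, and the ideal of the reduced surface $D=D_1\cup D_2\cup D_3$ contains germs
\[
w_2+(\text{order}\geq2),\qquad w_1^2-Q+(\text{order}\geq3).
\]
\end{enumerate}
\end{prop}

\begin{proof}
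For $(\lambda,\mu)\in J$ choose coordinates at $(x_{\lambda\mu},o)$ in which the branch coming from $\Sigma_i$ is $x_i=0$. After a general rescaling of the $x_i$, the form $Q$ is nonzero on the tangent line of $E$. Trivialize $\mathcal N$ near the marked points. Consider the triples $(s_0,s_1,s_2)$ of sections of $\mathcal N$ whose $1$-jet at the marked point of $\Sigma_i$ is
\[
(1,\ x_{i+1}-x_{i+2},\ 0)\qquad(\text{indices modulo }3),
\]
for all $i$ and all $(\lambda,\mu)\in J$. By Lemma \ref{interp} they form a nonempty affine space, and their values at any two other points are arbitrary.

A common zero at a given point is a condition of codimension $3>\dim\Sigma$. So a general triple defines a morphism $\phi=(s_0:s_1:s_2)$. Proportionality of the values at two given points has codimension $2$, while the pairs identified by $\nu$ form a set of dimension at most $1$. So $\iota$ makes only the prescribed identifications. As $\nu$ is an immersion, this proves (1).

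In the standard affine coordinates $w_1,w_2$ at $(1:0:0)$, the tangent plane of $D_i$ at $y_{\lambda\mu}$ is
\[
\Lambda_i=\{x_i=0,\ w_1=x_{i+1}-x_{i+2},\ w_2=0\}.
\]
These planes meet pairwise only at the origin. They define three disjoint lines on the smooth quadric $w_1^2=Q$ in $\PP^3=\{w_2=0\}$. For $k\geq2$ we have $H^1(\PP^1\times\PP^1,\OO(k-3,k))=0$, so a form of degree $k$ can be prescribed independently on the three planes. By Nakayama's lemma the restriction $\mm_M^k\to\bigoplus_i\mm_{D_i}^k$ at $y_{\lambda\mu}$ is surjective for $k\geq2$. Now $w_2$ restricts to an element of $\bigoplus\mm_{D_i}^2$, and $w_1^2-Q$ to an element of $\bigoplus\mm_{D_i}^3$. Subtracting elements of $\mm_M^2$ and $\mm_M^3$ with the same restrictions gives (2).
\end{proof}

Although $D$ has up to $n^2$ singular points, its equations have degree only $O(n)$ along the base and bounded degree along $Y$. To see this we use two standard theorems on a smooth projective variety $M$.
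\begin{itemize}
\item \emph{Nadel vanishing} \cite[\S9.4]{L04}. Let $\mathfrak a\neq0$ be an ideal sheaf and let $A,L$ be line bundles. If $\mathfrak a\otimes A$ is globally generated and $L\otimes A^{-k}$ is ample, then the multiplier ideal satisfies $H^i(K_M\otimes L\otimes\mathcal J(\mathfrak a^k))=0$ for $i>0$.
\item \emph{Mumford's theorem} \cite[\S1.8]{L04}. If $P$ is very ample and a coherent sheaf $\mathcal F$ satisfies $H^i(\mathcal F\otimes P^{-i})=0$ for all $i>0$, then $\mathcal F$ is globally generated.
\end{itemize}

\begin{prop}\label{regular}
There is a positive integer constant $a_0$ such that, for all $q$ and $J$, the sheaf $\II_D(p,81,27)$ is globally generated for $p\geq a_0n$.
\end{prop}

\begin{proof}
Let $\psi\colon\Sigma\to Y$ be the second component of $\iota$, and let $P_Y=\OO_E(3o)\boxtimes\OO(1)$. Let $\mathcal B$ be the pull-back of $\OO_{\tilde E}(3\cdot0)$ to $\Sigma$. Since $n$ is odd, the elements of $K$ add up to zero, and hence
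\[
\psi^*P_Y=\mathcal B^n\otimes\mathcal A\otimes\sigma^*\OO(4n).
\]
Put $\mathcal E=\sigma_*\OO_\Sigma$, a vector bundle of rank $7$. Choose $a>0$ such that $\mathcal A^{-1}\otimes\sigma^*\OO(a)$, $\mathcal B^{-1}\otimes\sigma^*\OO(a)$ and $\mathcal E(a)$ are globally generated. We may take $a$ constant, since $\Sigma_2$ differs from $\Sigma_1$ only by a projectivity. With $m=(a+4)n+a$, the bundle $\psi^*P_Y^{-1}\otimes\sigma^*\OO(m)$ is globally generated.

As $P_Y$ is very ample, the ideal of the graph of $\psi$ in $\Sigma\times Y$ is generated by sections of $\psi^*P_Y\boxtimes P_Y$. It is therefore a quotient of a sum of copies of $\sigma^*\OO(-m)\boxtimes P_Y^{-1}$. Push forward by the finite map $\sigma\times\mathrm{id}_Y$ and use the global generation of $\mathcal E(a)$. We obtain a presentation on $M$
\[
\OO(-m-a,-3,-1)^{\oplus N}\longrightarrow\pi^*\mathcal E\longrightarrow\iota_*\OO_\Sigma\longrightarrow0 .
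\]
Its $7\times7$ minors generate the zeroth Fitting ideal $\mathfrak a$ of $\iota_*\OO_\Sigma$. Thus $\mathfrak a\otimes A$ is globally generated for
\[
A=\OO(p_0,21,7),\qquad p_0=7(m+a)+\deg\det\mathcal E .
\]
Outside $\Theta$ we have $\iota_*\OO_\Sigma=\OO_D$, and so $\mathfrak a=\II_D$ there.

Outside $\Theta$ the surface $D$ is smooth of codimension $3$. Its blow-up has discrepancy $2$, which shows that $\mathcal J(\mathfrak a^3)=\II_D$ on $M\setminus\Theta$. Since $D$ is reduced and $D\setminus\Theta$ is dense in it, $\mathcal J(\mathfrak a^3)$ is a subsheaf of $\II_D$ of finite colength. The bundle $K_M^{-1}=\OO(3,0,3)$ is nef, so by Nadel vanishing $\mathcal J(\mathfrak a^3)\otimes A^3\otimes P^j$ has no higher cohomology for $j\geq1$. The same then holds for $\II_D\otimes A^3\otimes P^j$. As $\dim M=5$, Mumford's theorem shows that
\[
\II_D\otimes A^3\otimes P^6=\II_D(3p_0+6,81,27)
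\]
is globally generated. Finally, $3p_0+6$ is at most a constant times $n$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nodal threefolds and Zariski pairs}\label{threefolds}

\begin{defin}
Irreducible plane curves $B_1,\dots,B_N$ with only nodes and cusps form a \emph{Zariski $N$-plet} if they have the same degree, the same number of nodes and the same number of cusps, and no two of the pairs $(\PP^2,B_i)$ are homeomorphic.
\end{defin}

Fix a nonempty set $J\subset K\times K$, a surface $D$ as in Proposition \ref{config}, and integers $p_1,p_2\geq a_0n+11$. Put
\[
L_1=\OO(p_1,117,38),\qquad L_2=\OO(p_2,119,38),\qquad
\mathcal P=H^0(\II_D\otimes L_1)\oplus H^0(\II_D\otimes L_2).
\]
The two middle degrees are taken different in order to reach every large $d$ in Lemma \ref{degree}. For $F=(F_1,F_2)\in\mathcal P$ let $W=\{F_1=F_2=0\}\supset D$. We call $y\in W$ \emph{critical} if the vertical differentials of $F_1$ and $F_2$ at $y$ are linearly dependent. Let $R$ be the set of critical points, and call $B=\pi(R)$ the \emph{discriminant}.

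Suppose that the vertical differentials at $y$ span a line. We can then use one equation to eliminate a vertical coordinate, and $W$ becomes a hypersurface germ $f(s,t,u,v)=0$ with $\pi=(s,t)$. Put $f_0=f(0,0,u,v)$. We distinguish three types of critical points.
\begin{itemize}
\item[(F)] The curve $f_0=0$ has a node and $df(y)\neq0$.
\item[(N)] The curve $f_0=0$ has a node, $df(y)=0$, and the Hessian of $f$ is nondegenerate.
\item[(C)] The curve $f_0=0$ has a cusp, and $f$ is a versal deformation of it.
\end{itemize}
These conditions depend only on the $3$-jet of $F$. By the Morse lemma with parameters and by versality, in suitable coordinates with $\pi=(s,t)$ the germ of $W$ is respectively
\begin{equation}\label{forms}
uv=t,\qquad uv=st,\qquad v^2=u^3+su+t .
\end{equation}
The image of the germ of $R$ is respectively a smooth branch, a node and a cusp. Only in type (N) is $W$ singular.

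\begin{prop}\label{generic}
For general $F\in\mathcal P$ the following statements hold.
\begin{enumerate}
\item Every critical point has type {\rm(F)}, {\rm(N)} or {\rm(C)}. All points of type {\rm(N)} lie on $D$, and all points of $\Theta$ have type {\rm(N)}.
\item A fibre of $\pi$ with more than one critical point has exactly two. Both have type {\rm(F)}, and their branches of $B$ are transversal.
\item The curves $R$ and $B$ are irreducible, $R\to B$ is birational, and $B$ has only nodes and cusps.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{regular} the sheaves $\II_D\otimes L_i\otimes P^{-11}$ are globally generated. Hence the classes of $F$ in $(\II_{D,y}/\mm_y^4\II_{D,y})^{\oplus2}$, which we call its jets, can be prescribed independently at any three distinct points $y$. We use the usual dimension count: if a tuple of at most three distinct points varies in a family of dimension $k$, then for general $F$ an algebraic condition of codimension $l$ on the jets holds on a subfamily of dimension at most $k-l$.

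For (1) we consider four kinds of points. In each case the critical jets form an irreducible cone.

(a) \emph{Points outside $D$}, a set of dimension $5$. Here the jets are arbitrary. Being critical has codimension $4$: two values vanish, and a $2\times3$ matrix has rank at most $1$. A general critical jet has type (F). A critical jet which has neither type (F) nor type (C) falls into one of three cases. The matrix may be zero, which has codimension $8$. We may have $f_s(y)=f_t(y)=0$, which has codimension $6$. Or the Hessian of $f_0$ is degenerate and (C) fails, which has codimension at least $6$. So none of these occurs.

(b) \emph{Points of $D\setminus\Theta$ where $\pi|_D$ is \'etale}, a set of dimension $2$. There are coordinates $s,t,u,v,w$ with $\pi=(s,t)$ and $\II_D=(u,v,w)$. Being critical has codimension $2$, and it forces the full differentials of $F_1,F_2$ to be dependent. Thus type (N) is open among the critical jets. It is realized by $(w,\ su+tv+uv)$, so the other critical jets have codimension at least $3$ and do not occur.

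(c) \emph{The remaining points of $D\setminus\Theta$}, a set of dimension at most $1$. Here the differential of $\pi|_D$ has rank $1$, so we may assume that $\II_D=(v,w,t-\theta(s,u))$ with $\theta$ of order at least $2$. Being critical is the vanishing of the $2\times2$ determinant of the coefficients of $dv$ and $dw$, which has codimension $1$. Type (F) is open among the critical jets and is realized by $(w,\ t-\theta+uv)$. The other critical jets have codimension at least $2$ and do not occur.

(d) \emph{Points of $\Theta$}. By Proposition \ref{config}(2), the differential of every element of $\II_D$ is a multiple of $dw_2$. So all jets are critical, and type (N) is open among them. It is realized by the two germs in that proposition, because $w_1^2-Q$ is nondegenerate and so is its restriction to the plane spanned by $\partial/\partial w_1$ and the tangent line of $E$.

This proves (1). The counts also show that $R\cap D$ is finite.

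For (2), first suppose that one of two critical points in a fibre lies on $D$. They do not both lie in $\Theta$, since the grid points are distinct. So we can name them $y\in D$ and $y'\notin\Theta$. By (b), (c) and (d), the point $y$ imposes at least as many conditions as it has parameters. Given $y$, the point $y'$ has three parameters and imposes four conditions if $y'\notin D$. If $y'\in D$, it has no parameter and imposes at least one condition. Hence there is no such pair.

Outside $D$, triples in a fibre have $11$ parameters and impose $12$ conditions. Pairs have $8$ parameters and impose $8$ conditions. Among pairs of critical jets, those of type (F) with transversal branches form a dense open set, since the tangent line $f_s\,ds+f_t\,dt=0$ of a branch is arbitrary. This proves (2). Together with \eqref{forms} it shows that $R$ has pure dimension $1$, that $R\to B$ is generically injective, and that $B$ has only nodes and cusps.

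The curve $R$ is nonempty since it contains $\Theta$, and it remains to see that $R\setminus D$ is irreducible. We use the standard argument for Bertini's theorem, cf.\ \cite{J83}. Consider
\[
\{(F,y,y'):\ y\neq y'\text{ are critical points of $F$ outside $D$}\}.
\]
By independence of the jets, this is a locally trivial bundle with irreducible fibre over the space of pairs of distinct points of $M\setminus D$. So it is irreducible. If $\mathcal R$ denotes the curve $R\setminus D$ over the generic point of $\mathcal P$, it follows that $\mathcal R\times\mathcal R$ is irreducible over the function field of $\mathcal P$. The Galois group is then transitive on all ordered pairs of geometric components of $\mathcal R$, equal or not. So there is only one component, and the same holds for general $F$.
\end{proof}

From now on $F$ is general, and we write $B_J$ for $B$ when the dependence on $J$ matters.

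\begin{lem}\label{degree}
We have $\deg B=d_1p_1+d_2p_2$ with the coprime integers
\[
d_1=2989361,\qquad d_2=2984035 .
\]
\end{lem}

\begin{proof}
Let $h,e,\xi$ be the classes of $\OO(1,0,0),\OO(0,1,0),\OO(0,0,1)$, so that $e^2=0$ and $h^2e\xi^2=1$. The curve $R$ is the degeneracy locus of $L_1^{-1}\oplus L_2^{-1}\to\Omega_{M/\PP^2}$ on $W$. It has the expected dimension, and it is generically reduced by \eqref{forms}. Since $c(\Omega_{M/\PP^2})=(1-\xi)^3$, the Porteous formula \cite[\S14.4]{F84} gives
\[
\deg B=h\cdot R=hL_1L_2\bigl(3\xi^2-3\xi(L_1+L_2)+L_1^2+L_1L_2+L_2^2\bigr).
\]
For $L_i=p_ih+k_ie+r\xi$ this equals
\[
p_1(\beta k_1+\alpha k_2)+p_2(\alpha k_1+\beta k_2),\qquad \alpha=10r^2-12r+3,\quad\beta=8r^2-6r .
\]
With $r=38$ we have $\alpha=13987$ and $\beta=11324$, and $(k_1,k_2)=(117,119)$ gives the stated values. They are coprime because $d_1-d_2=2\cdot2663$, the number $2663$ is prime, and $d_2=1120\cdot2663+1475$ is odd.
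\end{proof}

Let $C_x\subset Y$ be the fibre of $W$ over $x\in\PP^2$. By adjunction, the genus $g$ of the smooth fibres depends only on the numbers $117$, $119$ and $38$. In particular it is a constant.

\begin{lem}\label{fibres}
Every fibre $C_x$ is irreducible, and the fundamental group of its normalization surjects onto $\pi_1(E)$.
\end{lem}

\begin{proof}
Regard $F_1,F_2$ as sections on $Y=\pi^{-1}(x)$, and let $S=\{F_2+\eta F_1=0\}$ for a general $\eta\in H^0(\OO_E(2o))$. By Bertini's theorem $S$ is smooth outside $C_x$. It is smooth at the smooth points of $C_x$. At the singular points of $C_x$ it is smooth too, since there $dF_1$ and $dF_2$ do not both vanish and $\eta$ is general. The curve $C_x$ is the divisor of $F_1$ on the ample surface $S$, and it has at most two singular points, which are nodes or cusps.

Blow up these points on $S$, with exceptional curves $e_j$. The strict transform $\tilde C_x$ is smooth, of class $L_1-2\sum e_j$. This class is ample, because $4P_Y-\sum e_j$ is ample for at most two points and $L_1-8P_Y$ is nef. Apply the Lefschetz hyperplane theorem to $\tilde C_x$ in the blow-up and to $S$ in $Y$. It shows that $\tilde C_x$ is connected and that $\pi_1(\tilde C_x)$ surjects onto $\pi_1(S)=\pi_1(Y)=\pi_1(E)$.
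\end{proof}

We now introduce the invariant which tells the curves $B_J$ apart.

\begin{defin}
Let $B$ be any irreducible plane curve with only nodes and cusps, and let $U=\PP^2\setminus B$. Consider a local system $\VV$ of $\FF_q$-vector spaces of rank $b$ on $U$ and a linear map $\gamma\colon\FF_q^3\to H^1(U,\VV)$. For a node $x$ of $B$ and a small ball $\Omega$ around it, put
\[
Z_x=\ker\bigl(\FF_q^3\xrightarrow{\ \gamma\ }H^1(U,\VV)\longrightarrow H^1(\Omega\setminus B,\VV)\bigr).
\]
The \emph{spectrum} of $(\VV,\gamma)$ is the set of subspaces $\{Z_x: x\text{ a node of }B\}$. We denote by $\Sp_{q,b}(B)$ the set of the spectra of all such pairs $(\VV,\gamma)$.
\end{defin}

\begin{lem}\label{invariant}
Let $B,B'$ be singular irreducible curves of degree $d\geq4$ with only nodes and cusps.
\begin{enumerate}
\item The set $\Sp_{q,b}(B)$ has at most $q^{(b^2+3b)d}$ elements.
\item If the pairs $(\PP^2,B)$ and $(\PP^2,B')$, or merely the two complements, are homeomorphic, then $\Sp_{q,b}(B)=\Sp_{q,b}(B')$.
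\end{enumerate}
\end{lem}

\begin{proof}
By the Zariski--van Kampen theorem, $\pi_1(U)$ has $d$ generators. So there are at most $q^{b^2d}$ local systems $\VV$ up to isomorphism, and $\dim H^1(U,\VV)\leq bd$ for each of them. This gives (1).

The space $Z_x$ depends on $x$ only through the image of $\pi_1(\Omega\setminus B)$ in $\pi_1(U)$, up to conjugacy. So for (2) it suffices to show that the homeomorphism matches these subgroups. This is clear for a homeomorphism of pairs, which sends nodes to nodes.

For complements we use the boundary $\partial$ of a regular neighbourhood of $B$. It is the union of the exteriors of the links of the singular points and of a circle bundle over $B$ minus small balls around these points. The base of this bundle has negative Euler number, since $B$ has arithmetic genus at least $3$. A cusp contributes a trefoil exterior, whose Seifert fibre is not the meridian. A node contributes a thickened torus, which joins two boundary tori of the bundle in such a way that their fibres form a basis of its first homology. So the fibrations match along none of the tori. Hence $\partial$ is a Haken manifold whose JSJ decomposition has one torus for each singular point. The tori of the nodes are exactly the non-separating ones, and each is a deformation retract of the corresponding $\overline\Omega\setminus B$.

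The group $\pi_1(\partial)$ is the fundamental group of the end of $U$. So a homeomorphism $U\to U'$ induces an isomorphism $\pi_1(\partial)\to\pi_1(\partial')$, compatible up to conjugacy with the maps to $\pi_1(U)\cong\pi_1(U')$. An isomorphism between the groups of closed Haken manifolds is induced by a homeomorphism \cite{W68}, and the JSJ tori are unique up to isotopy \cite{JS79,Jo79}. Thus the subgroups attached to the nodes correspond.
\end{proof}

Fix an isomorphism $\chi\colon K\to\FF_q^*$, and put
\[
Z_{\lambda\mu}=\{(a_1,a_2,a_3)\in\FF_q^3:\ \chi(\lambda)a_1+\chi(\mu)a_2+a_3=0\}.
\]
These are $n^2$ distinct planes, and none of them is a coordinate plane.

\begin{theo}\label{detect}
For $b=2g-2$ there is a spectrum $\mathcal S_J\in\Sp_{q,b}(B_J)$ such that
\[
J=\{(\lambda,\mu): Z_{\lambda\mu}\in\mathcal S_J\}.
\]
\end{theo}

\begin{proof}
The covering $\tilde E\to E$ and the character $\chi$ define a nontrivial local system $\LL$ of rank one over $\FF_q$ on $E$. We choose conventions so that its pull-back to $\tilde E$ has a nowhere zero section $\tau$ with $\tau(z+\lambda)=\chi(\lambda)\tau(z)$. We write $\LL$ also for its pull-back to any subset of $M$. The map $D_i\cong\Sigma_i\to E$ factors through $\tilde E$, so $\tau$ gives a nowhere zero section $\tau_i$ of $\LL$ on $D_i$. By \eqref{marked},
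\begin{equation}\label{labels}
(\tau_1,\tau_2,\tau_3)(y_{\lambda\mu})=(\chi(\lambda),\chi(\mu),1)\cdot\tau(0).
\end{equation}

Let $W^\circ$ be the smooth locus of $W$. Each $D_i\cap W^\circ$ is a smooth closed divisor in it. Let $c_i$ be the image of $\tau_i$ under the Gysin map
\[
H^0(D_i\cap W^\circ,\LL)\longrightarrow H^2(W^\circ,\LL),
\]
and put $c(a)=\sum a_ic_i$ for $a\in\FF_q^3$.

By Lemma \ref{fibres}, $\LL$ has no nonzero section on the smooth locus of any fibre. By Poincar\'e duality on the normalization, the same lemma gives $H^2(C_x,\LL)=0$ for all $x$. For $\Omega\subset\PP^2$ write $W_\Omega=W\cap\pi^{-1}(\Omega)$. Over $U=\PP^2\setminus B$ the map $W_U\to U$ is smooth and proper, and the only nonzero direct image of $\LL$ is the local system $\VV=R^1\pi_*\LL$, of rank $2g-2$. The Leray spectral sequence gives
\[
H^2(W_U,\LL)=H^1(U,\VV),
\]
compatibly with restriction to open subsets of $U$. Let $\gamma(a)$ be the restriction of $c(a)$ to $W_U$, and let $\mathcal S_J$ be the spectrum of $(\VV,\gamma)$.

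Let $x$ be a node of $B$ and $\Omega$ a small ball around it, and put $W^\circ_\Omega=W^\circ\cap W_\Omega$. We claim that the restriction
\[
H^2(W_\Omega^\circ,\LL)\longrightarrow H^2(W_{\Omega\setminus B},\LL)
\]
is injective. Removing $C_x\cup R$ from the manifold $W_\Omega^\circ$ does not change $H^2$, since this set has complex codimension $2$. What remains of $\pi^{-1}(B)$ is a smooth hypersurface $\Delta$, and the kernel in question is the Gysin image of $H^0(\Delta,\LL)$. This group is zero because $\Delta$ is a union of smooth loci of fibres. The claim follows, and therefore
\[
Z_x=\{a: c(a)\text{ vanishes on }W_\Omega^\circ\}.
\]

We have $H^2(W_\Omega,\LL)=H^2(C_x,\LL)=0$. So if $W$ is smooth along $C_x$, then $Z_x=\FF_q^3$. Otherwise $W_\Omega$ has exactly one singular point $y$, which has type (N) and lies on $D$. Let $G$ be a small conical neighbourhood of $y$ in $W$. By the Mayer--Vietoris sequence, the restriction
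\[
H^2(W_\Omega^\circ,\LL)\longrightarrow H^2(G\setminus\{y\},\LL)
\]
is injective. The link of $y$ is $S^2\times S^3$, so the target is the stalk $\LL_y$.

A smooth surface through $y$ in $W$ is a plane of the cone in suitable coordinates. Indeed, if it is $z_1=z_2=0$ in $\CC^4$, then $W$ is $z_1g_1+z_2g_2=0$, and $z_1,z_2,g_1,g_2$ are coordinates because the Hessian is nondegenerate. The punctured cone is a $\CC^*$-bundle over $\PP^1\times\PP^1$ with second cohomology $\ZZ^2/\ZZ(1,1)$, and the class of a plane is a generator. Its sign is irrelevant in characteristic $2$. Hence
\[
Z_x=\Bigl\{a:\ \sum_{i\,:\,y\in D_i}a_i\tau_i(y)=0\Bigr\}.
\]
If $y\notin\Theta$, then $y$ lies on exactly one $D_i$ and $Z_x$ is a coordinate plane. If $y=y_{\lambda\mu}$, then $Z_x=Z_{\lambda\mu}$ by \eqref{labels}. By Proposition \ref{generic} every point of $\Theta$ occurs in this way, and the theorem follows.
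\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Zariski multiplets}\label{multiplets}

We begin with the upper bound. It is a refined B\'ezout estimate, cf.\ \cite[\S12.3]{F84}, for curves with ordered singular points. Dividing by the number of orderings saves a factor $\log d$ in the exponent.

\begin{prop}\label{upper}
The reduced plane curves of degree $d$ with only nodes and cusps have at most $2^{12d^2}$ embedded topological types.
\end{prop}

\begin{proof}
We may assume $d\geq2$. Fix the numbers $\delta$ of nodes and $\kappa$ of cusps, and note that $k=\delta+\kappa\leq d^2/2$. Let $\PP^N$ be the space of curves $f=0$ of degree $d$. Let $X\subset\PP^N\times(\PP^2)^k$ be the set of tuples $(f,x_1,\dots,x_k)$ such that the three partial derivatives of $f$ vanish at every $x_j$, and the six $2\times2$ minors of its Hessian matrix vanish at $x_j$ for $j>\delta$. The latter condition says that the singular point $x_j$ is not a node.

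Let $X^\circ\subset X$ be the set where the $x_j$ are distinct, the first $\delta$ are nodes, the others are cusps, and the curve has no further singular point. It is open in $X$ by semicontinuity of the Milnor number. On each irreducible component of $X^\circ$ the curves form a connected equisingular family, so they have the same embedded topological type \cite[Chapter 1]{Di92}.

Let $h,\zeta_1,\dots,\zeta_k$ be the hyperplane classes of the factors. An effective cycle has nonnegative coefficients in the basis of monomials in these classes. If $T$ is irreducible and $H$ is a hypersurface, the classes of the components of $T\cap H$ add up to at most $(1+[H])[T]$, coefficient by coefficient. Indeed, either $T\subset H$ or the intersection is proper. By induction on the equations, the classes of all components of $X$ add up to at most
\[
\prod_{j=1}^k(1+h+d\zeta_j)^3(1+2h+2d\zeta_j)^6 .
\]
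Set $h=1$ and take the coefficient of $\zeta_1^2\cdots\zeta_k^2$. Summing over the closures $T$ of the components of $X^\circ$, we find
\[
\sum_T[T]\cdot h^{\dim T}\ \leq\ (3^35^6d^2)^k\ \leq\ (2^{19}d^2)^k .
\]
Each $T$ is generically finite over its image in $\PP^N$, and $[T]\cdot h^{\dim T}$ is at least the degree of this map. The group $\mathfrak S_\delta\times\mathfrak S_\kappa$ acts freely on $X^\circ$ without changing the curve. So each orbit of components contributes at least $\delta!\,\kappa!$ to the sum, and it gives a single topological type. The total number of types is therefore at most
\[
\sum_{k\leq d^2/2}\ \sum_{\delta+\kappa=k}\frac{(2^{19}d^2)^k}{\delta!\,\kappa!}
=\sum_{k\leq d^2/2}2^{21k}\,\frac{(d^2/2)^k}{k!}
\leq2^{21d^2/2}\exp(d^2/2)\leq2^{12d^2}.\qedhere
\]
\end{proof}

It remains to prove the first part of Theorem \ref{main}.

\begin{theo}
There is a constant $c>0$ such that for every sufficiently large $d$ there are at least $2^{cd^2}$ irreducible plane curves of degree $d$ with only nodes and cusps, with the same numbers of each, and with pairwise non-homeomorphic complements.
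\end{theo}

\begin{proof}
Let $q$ be the largest power of $2$ with
\[
(d_1+d_2)(a_0q+11)+d_1d_2\leq d .
\]
For large $d$ we have $4\leq q\leq d$ and $n=q-1\geq c'd$, with a constant $c'>0$. Since $d_1$ and $d_2$ are coprime, every integer which is at least $d_1d_2$ is a nonnegative integral combination of them. So we can write $d=d_1p_1+d_2p_2$ with $p_1,p_2\geq a_0n+11$.

By Proposition \ref{generic} and Lemma \ref{degree}, each of the $2^{n^2}-1$ nonempty sets $J\subset K\times K$ gives a singular irreducible curve $B_J$ of degree $d$ with only nodes and cusps. Let $b$ be the constant $2g-2$. If the complement of $B_{J'}$ is homeomorphic to that of $B_J$, then $\mathcal S_{J'}\in\Sp_{q,b}(B_J)$ by Lemma \ref{invariant}(2). By Theorem \ref{detect} the spectrum $\mathcal S_{J'}$ determines $J'$. So by Lemma \ref{invariant}(1), one homeomorphism type of complement accounts for at most $d^{(b^2+3b)d}$ sets $J'$.

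The numbers of nodes and cusps take at most $d^4$ pairs of values. Hence for one such pair there are $N_d$ curves with pairwise non-homeomorphic complements, where
\[
\log_2N_d\ \geq\ n^2-1-\bigl((b^2+3b)d+4\bigr)\log_2d\ \geq\ \tfrac12(c'd)^2
\]
for all large $d$.
\end{proof}

\begin{rem}
We have not tried to optimize the constants, and the value of $c$ given by the proof is very small. The numbers of nodes and cusps are selected by the pigeonhole principle, so we make no claim about the particular values which occur in \cite{LP18}. Our invariant uses the fundamental group of the complement together with the local subgroups at the nodes. We do not know whether a multiplet of this size can be distinguished by the abstract fundamental groups alone.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
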